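# Purity for the Artin conductor, and conductor–discriminant inequalities at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on any regular scheme, including in mixed characteristic, a bound for the Artin conductor of an étale sheaf that holds in codimension one holds along every trait of positive residue characteristic. It follows that the conductor of a smooth hypersurface or complete intersection, of any dimension, divides its discriminant. For plane, hyperelliptic and superelliptic curves we prove a stronger inequality, which also counts the components of the minimal regular model. No prime is excluded.

## 1. Introduction

A *trait* is the spectrum of a discrete valuation ring $\mathcal O$ with perfect residue field. Write $K$ for its fraction field and $\nu$ for its normalized valuation, and let $\ell$ be a prime invertible in $\mathcal O$. The Artin conductor of an $\ell$-adic representation $V$ of the absolute Galois group of $K$ is
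$$a(V)=\dim V/V^{I}+\operatorname{Sw}V,$$
where $I$ is the inertia group. We use the same definition when $V$ is a finite abelian $\ell$-group, with $\dim$ meaning length.

Bouw and Wewers [BW] compute the conductor exponent $f=a(H^1)$ of a curve $y^n=P(x)$ when the residue characteristic $p$ does not divide $n$. At wild primes, and for more general varieties, even bounding the conductor by the discriminant has been open. Such a bound is what one needs to tabulate varieties by conductor, or to find bad Euler factors from the functional equation.

### Previous results

For a curve, let $N$ be the number of geometric components of the special fibre of its minimal regular model, and let $\Delta$ be the discriminant of an integral equation.

* The inequality $f+N-1\le\nu(\Delta)$ is due to Ogg and Saito [Sa1] in genus 1 and to Liu [Li1] in genus 2.
* Obus and Srinivasan [OS] proved it for hyperelliptic curves when $p\ne2$. Obus, Srinivasan and Stewart [OSS, St] treated $y^n=P(x)$ when $p\nmid n$, allowing repeated factors in $P$ and strengthening a bound of Kohls.
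* Sutherland asked whether $f\le\nu(\Delta)$ for smooth plane curves [BKSW, §5.2]. Booker and Sutherland [BS, §5] obtain this for quartics under extra hypotheses, such as squarefree reduction, and expect it to hold without them. Enokizono [En] proved related inequalities over $\mathbb C$.
* On smooth varieties over a field, Hu and Yang [HY, §4] bound the total dimension of a sheaf along any curve by its generic ramification. They use the Deligne–Laumon theorem [La] and a fibration having the curve as a fibre. No such fibration exists for a horizontal curve on an arithmetic surface. In mixed characteristic, Kato's theory [Ka2] gives comparable control in rank one.

### New results

**Theorem A (purity).** *Let $S$ be a regular noetherian $\mathbb Z[1/\ell]$-scheme and $U\subset S$ a dense open subscheme. Let $\mathcal F$ be a lisse $\mathbb Q_\ell$-sheaf, or a locally constant sheaf of finite abelian $\ell$-groups, on $U$. Let $D_i$ be the codimension-one components of $S\setminus U$, and let $c_i\ge0$ be real numbers. For traits $\varphi:\operatorname{Spec}\mathcal O\to S$ whose generic point maps into $U$, consider the inequality*
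$$a(\varphi^*\mathcal F)\le\sum_i c_i\,\nu(\varphi^*D_i).\tag{1}$$
*If (1) holds whenever the closed point maps to the generic point of some $D_i$, then it holds for every such trait of residue characteristic $p>0$.*

Let $V$ be the generic stalk of $\mathcal F$ and $I_i$ the inertia group along $D_i$. If the generic point of $D_i$ has characteristic zero, the hypothesis at $D_i$ clearly holds with
$$c_i=\dim V/V^{I_i}.\tag{2}$$
Thus, when all $D_i$ are horizontal, monodromy in characteristic zero bounds the wild ramification at every integral point, however singular the divisor is.

In general one can take $c_i=\int_0^\infty\dim V/V^{G_i^j}\,dj$, where $G_i^j$ is the non-logarithmic Abbes–Saito filtration at $D_i$. Indeed, under an extension of ramification index $e$, the group $G^{ej}$ maps into $G^j$ ([AS]; [Sa2, §3.3]).

In the next two theorems, $\mathcal O$ has perfect residue field of arbitrary characteristic $p>0$.

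**Theorem B.** *Let $X\subset\mathbb P^M_K$ be a smooth complete intersection of dimension $q\geq 1$, defined by forms $F_1,\dots,F_{M-q}$ over $\mathcal O$ of degrees at least 2. Then*
$$a\big(H^q(X_{\bar K},\mathbb Q_\ell)\big)\le\nu\big(\operatorname{Disc}(F_1,\dots,F_{M-q})\big),$$
*where $\operatorname{Disc}$ is the primitive integral discriminant.*

**Theorem C.** *The inequality $f+N-1\le\nu(\Delta)$ holds for each of the following curves of genus $g\ge2$, given by equations over $\mathcal O$ with $\Delta\neq0$:*

1. *a plane curve $F=0$, with $\Delta=\operatorname{Disc}F$;*
2. *a hyperelliptic curve $y^2+Qy=P$, where $Q,P$ are binary forms of degrees $g+1$ and $2g+2$, with $\Delta=2^{-4g-4}\operatorname{disc}(Q^2+4P)$;*
3. *a curve $y^n=P$, where $n\ge3$ and $P$ is a binary form of degree $m$ divisible by $n$, with $\Delta=n^{n(m-2)}\operatorname{disc}(P)^{n-1}$.*

Case 1 answers Sutherland's question in a stronger form. Case 2 includes $p=2$, and case 3 includes $p\mid n$.

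### Method

To prove Theorem A, we replace the missing fibration by deforming the trait with Teichmüller parameters. The result behaves like an open disc, in the spirit of Fargues and Fontaine [FF]. The original trait lies at its boundary, while its classical points map to points of $S$ of codimension at most one. We then prove a maximum principle for conductors on this disc.

Our local conductors are those of Kato [Ka1] and Huber [Hu]. The descent through smaller discs resembles local proofs of semistable reduction such as [AW]. Theorem C is proved independently, in §6.

## 2. Conductors of oriented valuations

An *oriented valuation* on a ring $B$ is a valuation $\xi:B\to\Gamma\cup\{\infty\}$, with value group $\Gamma$ and algebraically closed residue field of characteristic $p$, together with a surjection $\operatorname{ord}:\Gamma\to\mathbb Z$ with divisible kernel. The homomorphism $\operatorname{ord}$ need not preserve order. We extend it linearly to $\Gamma\otimes\mathbb Q$ and write $\operatorname{ord}x=\operatorname{ord}\xi(x)$.

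Fix a finite group $G$, an étale $G$-torsor $B'/B$, and a finite abelian $\ell$-group $V$ with $G$-action, where $\ell\ne p$. Let $\chi$ be the sum of the Brauer characters of the composition factors of $V$.

Choose an extension $\xi'$ of $\xi$ to $B'$. Let $H$ be its stabilizer and $e\le|H|$ its ramification index. The image under $\operatorname{ord}$ of the value group of $\xi'$ is $\frac1e\mathbb Z$. Call $\xi$ *defectless* if $e=|H|$, and assume this.

Choose $T$ in the valued field of $\xi'$ with $\operatorname{ord}T=1/e$. Then $1,T,\dots,T^{e-1}$ is a basis over the decomposition field, and its values are distinct modulo $\Gamma$. Expanding in this basis gives, for $1\neq\sigma\in H$,
$$\xi'(\sigma T/T-1)=\min_{x\ne0}\xi'(\sigma x/x-1).$$
Hence $j(\sigma)=\operatorname{ord}(\sigma T/T-1)$ is independent of $T$. It vanishes outside the wild inertia group, which is a $p$-group. Define
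$$a_\xi(V)=\dim V/V^H+\sum_{\sigma\ne1}j(\sigma)\big(\dim V-\chi(\sigma)\big),\tag{3}$$
summing over the elements of $H$ of $p$-power order. This number is real, since $j(\sigma^{-1})=j(\sigma)$, and is independent of $\xi'$. For a discrete valuation with its usual orientation, it is the Artin conductor.

Write $\xi_n\to\xi$ if, for all $x,y\in B$ with $\xi(y)\ne\infty$, we have for $n\gg0$
$$\xi_n(y)\ne\infty,\qquad \operatorname{ord}_{\xi_n}y=\operatorname{ord}_\xi y,\qquad \xi_n(x)\ge\xi_n(y)\iff\xi(x)\ge\xi(y).$$

**Lemma 1.** *If $\xi_n\to\xi$ and all are defectless, then $a_{\xi_n}(V)=a_\xi(V)$ for $n\gg0$.*

*Proof.* It suffices to prove equality for almost all $n$ with respect to an arbitrary nonprincipal ultrafilter. Let $\mathfrak p$ be the support of $\xi$. Choose extensions $\xi_n'$. Their ultraproduct is a valuation $\xi^*$ on $B'_{\mathfrak p}$, with values in the ultraproduct $\Gamma^*$ of the groups $\Gamma_n\otimes\mathbb Q$.

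By hypothesis, $\xi(y)\mapsto\xi^*(y)$ for $y\in B_{\mathfrak p}^\times$ embeds $\Gamma$ in $\Gamma^*$, preserving order and $\operatorname{ord}$. Elements of $\mathfrak pB_{\mathfrak p}$ have value above $\Gamma$.

Let $u\in B'_{\mathfrak p}$, and take a monic equation for $u$ over $B_{\mathfrak p}$. It shows that $\xi^*(u)$ lies either in the convex hull of $\Gamma$ or above it. In the first case, two terms of the equation attain the minimal value. Their coefficients are units, so $\xi^*(u)\in\Gamma\otimes\mathbb Q$. Put $\xi'(u)=\xi^*(u)$ in the first case and $\xi'(u)=\infty$ in the second. This defines an extension of $\xi$. If $\xi'(u)\ne\infty$, then $\operatorname{ord}_{\xi'_n}u=\operatorname{ord}_{\xi'}u$ for almost all $n$.

For almost all $n$, the stabilizer of $\xi_n'$ is one fixed group $H^*$. It is contained in the stabilizer $H$ of $\xi'$. Choose $T\in B'_{\mathfrak p}$ with $\operatorname{ord}_{\xi'}T=1/|H|$. The same equality holds for almost all $\xi'_n$, which forces $H^*=H$. Applying the previous paragraph to $\sigma T-T$ shows that all terms in (3) agree. ∎

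Now let $M$ be a field with a valuation $v$ of value group $\mathbb R$ and residue field $k(z)$, where $k$ is algebraically closed of characteristic $p$. Fix a homomorphic section $\gamma\mapsto\pi^\gamma$ of $v$, and let $\tilde x$ be the residue of $x/\pi^{v(x)}$. For $\alpha\in\mathbb P^1(k)$ put
$$\xi_\alpha(x)=(v(x),\operatorname{ord}_\alpha\tilde x)\in\mathbb R\times\mathbb Z,$$
ordered lexicographically. Orient $\xi_\alpha$ by $\operatorname{ord}_\alpha\tilde x$ if $\alpha\in k$, and orient $\xi_\infty$ by $-\operatorname{ord}_\infty\tilde x$. Then
$$\operatorname{ord}_{\xi_\infty}x=\sum_{\alpha\in k}\operatorname{ord}_{\xi_\alpha}x.\tag{4}$$

**Lemma 2.** *Suppose every finite separable extension of the completion of $M$ has degree equal to its residue degree. Then, for any $G$-torsor over $M$, all $\xi_\alpha$ are defectless, almost all $a_{\xi_\alpha}(V)$ vanish, and*
$$a_{\xi_\infty}(V)\le\sum_{\alpha\in k}a_{\xi_\alpha}(V).$$

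*Proof.* Complete $M$ and replace $G$ by a decomposition group, so that the torsor is a Galois field extension $M'/M$. Its residue field is $k(Z)$ for a smooth projective curve $Z$ of degree $|G|$ over $\mathbb P^1$. The kernel $P$ of the action of $G$ on $Z$ is a $p$-group. The map $Z/G\to\mathbb P^1$ is purely inseparable of degree $|P|$, so $Z/G$ has genus zero.

Extensions of $\xi_\alpha$ correspond to points $y\in Z$ above $\alpha$. The ramification index at $y$ is the order of the stabilizer $G_y$. So $\xi_\alpha$ is defectless.

The ring $\mathcal O_{M'}$ is finite free over $\mathcal O_M$. For $1\ne\sigma\in P$, the minimum $\gamma$ of $v(\sigma x-x)$ on $\mathcal O_{M'}$ is therefore attained and positive. The reduction of $(\sigma-1)/\pi^\gamma$ is a nonzero $k$-derivation of $k(Z)$, that is, a rational vector field. Let $i_y(\sigma)$ be its order at $y$. For $\sigma\in G_y\setminus P$, let $i_y(\sigma)=\operatorname{ord}_y(\sigma u-u)$, where $u$ is a uniformizer at $y$. The degree of the tangent bundle and the Hurwitz formula give
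$$\sum_y i_y(\sigma)=2-2g_Z\quad(1\ne\sigma\in P),\qquad
\sum_y\sum_{\sigma\in G_y\setminus P}i_y(\sigma)=|P|(2g_Z-2)+2|G|.\tag{5}$$

Let $b_\alpha$ be the conductor (3) for the orientation $+\operatorname{ord}_\alpha$, also when $\alpha=\infty$. Taking for $T$ a lift of $u$, we find $j(\sigma)=(i_y(\sigma)-1)/|G_y|$ for this orientation. Let $H$ be the stabilizer of a point above $\infty$. Reversing the orientation changes the sign of $j$, so $a_{\xi_\infty}=2\dim V/V^H-b_\infty$. We must therefore prove
$$\sum_{\alpha\in\mathbb P^1}b_\alpha\ge2\dim V/V^H.\tag{6}$$
Since $\ell\neq p$, the module $V^P$ is a direct summand of $V$, and two cases suffice.

*Case $V=V^P$.* Here $b_\alpha$ is the classical Artin conductor of the middle extension sheaf on $Z/G$ defined by $V$. By the Grothendieck–Ogg–Shafarevich formula, its Euler characteristic on the complement of $\infty$ is
$$\dim V-\sum_{\alpha\in k}b_\alpha-\operatorname{Sw}_\infty.$$
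On an affine curve this is at most $\dim H^0=\dim V^G\le\dim V^H$. This gives (6).

*Case $V^P=0$.* On a nontrivial coset $\sigma P\subset G_y$, the function $i_y$ is constant. If its value is not 1, then $\langle\sigma,P\rangle$ is a $p$-group, and $\sum_{\tau\in P}\chi(\sigma\tau)=0$ because $V^P=0$. Likewise $\sum_{\tau\in P}\chi(\tau)=0$. Thus (3) becomes
$$|G_y|\,b_\alpha=\dim V\sum_{\sigma\in G_y\setminus P}i_y(\sigma)+\sum_{1\ne\sigma\in P}i_y(\sigma)\big(\dim V-\chi(\sigma)\big).$$
This vanishes for almost all $y$. Summing over $y$ and using (5) gives $|G|\sum_\alpha b_\alpha=2|G|\dim V$. So (6) is an equality. ∎

## 3. A disc in mixed characteristic

Let $k$ be algebraically closed of characteristic $p$, and let $C=k((\varpi^{\mathbb R}))$ be the field of Hahn series, with valuation $v$. It is algebraically closed and spherically complete. Let $\Lambda=W(\mathcal O_C)$, with Teichmüller map $[\,\cdot\,]$, and put
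$$\pi^\gamma=[\varpi^\gamma],\qquad\mathfrak n=\bigcup_{\gamma>0}\pi^\gamma\Lambda.$$
Fix $\gamma_0>0$ and $h\in(t,\pi^{\gamma_0})\Lambda[[t]]$. Our disc is the ring
$$R=\Lambda[[t]]/(p-h).$$

We use the tilting correspondence in the following form [Ke, §§1.4–1.5]. Let $\Omega\supset C$ be a perfect complete real-valued field, and let $d\in p+\pi^\gamma W(\mathcal O_\Omega)$ with $\gamma>0$.

* The ring $W(\mathcal O_\Omega)/d$ is the valuation ring of a complete field $L$. Each of its elements is a unit times some $[a]$, and $v([a])=v(a)$.
* For real $0<\delta\le v(p)$, the map $a\mapsto[a]$ induces a ring isomorphism $\mathcal O_\Omega/\varpi^\delta\cong\mathcal O_L/\pi^\delta$.
* The same construction gives a degree-preserving equivalence between finite extensions of $\Omega$ and of $L$.

If $p\mid d$, then $L=\Omega$ and these statements are trivial.

### Points of the disc

For $w\in\mathfrak n$, put $s=t-w$. By tilting, $R/s$ is the valuation ring of an algebraically closed field $L_w$. Dividing repeatedly by $s$ in $\Lambda[[s]]$, modulo $p-h$, gives every $x\in R$ an expansion
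$$x=\sum_{n\ge0}u_n[a_n]s^n,\qquad a_n\in\mathcal O_C,\quad u_n\in1+\mathfrak m_\Lambda.\tag{7}$$
The expansion need not be unique.

For $\rho>0$, let $\Omega$ be the completion of $C(\tau^{1/p^\infty})$ for the Gauss valuation with $v(\tau)=\rho$. Map $\Lambda[[s]]$ to $W(\mathcal O_\Omega)$ by $s\mapsto[\tau]$, and let $d$ be the image of $p-h$. We obtain a map $R\to\mathcal O_L$, and hence a valuation $v_{w,\rho}$ on $R$. The residue $z$ of $s/\pi^\rho$ is transcendental over $k$. So the terms of least value in (7) cannot cancel, and
$$v_{w,\rho}(x)=\min_n\big(v(a_n)+n\rho\big).\tag{8}$$
In particular $R$ is a domain. On $M=\operatorname{Frac}R$, this valuation has value group $\mathbb R$ and residue field $k(z)$. Also, by (7), $R_{(s)}$ is a discrete valuation ring with residue field $L_w$.

The same non-cancellation argument, applied to an expansion in $t-w'$, gives:

**Recentring.** *If $w'\in\mathfrak n$ and $(w'-w)/\pi^\rho$ is $v_{w,\rho}$-integral with residue $\alpha\in k$, then $v_{w',\rho}=v_{w,\rho}$, and the new residue coordinate is $z-\alpha$.*

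**Lemma 3.** *The valued field $(M,v_{w,\rho})$ satisfies the hypothesis of Lemma 2.*

*Proof.* We transfer the statement from characteristic $p$, by an approximation argument familiar from fields of norms.

Let $M_0\subset L$ be the completion of $M$, and put $M_m=M_0([\tau^{1/p^m}])$. The extension $M_m/M_0$ has degree and residue degree $p^m$. Let $E_m\subset\Omega$ be the completion of $C(\tau^{1/p^m})$. Both $M_m$ and $E_m$ have residue field $k(z^{1/p^m})$.

Fix a real number $0<\delta\le v(p)$. Quotients of polynomials over $\mathcal O_C$ in $(\tau/\varpi^\rho)^{1/p^m}$, with denominator of value zero, are dense in $\mathcal O_{E_m}$. Hence every class in $\mathcal O_{E_m}/\varpi^\delta\subset\mathcal O_L/\pi^\delta$ lifts to $\mathcal O_{M_m}$. By successive approximation, $M_\infty=\bigcup M_m$ is dense in $L$.

Let $M'/M_0$ be finite separable. Put $L'=M'L$ and $q=[L':L]$, and let $\Omega'/\Omega$ correspond to $L'/L$. By Krasner's lemma, $\Omega'=\Omega(\theta_0)$ with $\theta_0$ integral and separable of degree $q$ over $E_0$. Put $\theta=\theta_0^{1/p^n}$. For large $n$, the discriminant of its minimal polynomial $\Phi$ over $E_n$ has value $\eta<\delta/3$.

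For $m\ge n$, the extension $E_m(\theta)/E_m$ has degree $q$. The Grauert–Remmert stability theorem [BGR, §5.3.2] says that finite extensions of $E_m$ have no defect. Since the value group is $\mathbb R$, the residue degree is $q$. Moreover,
$$\varpi^\eta\,\mathcal O_{E_m(\theta)}\subset\mathcal O_{E_m}[\theta].$$

Lift $\Phi$ modulo $\varpi^\delta$ to a monic polynomial over $\mathcal O_{M_n}$. By Hensel's lemma, the lift has a simple root $\theta'\in L'$ with $v(\theta'-[\theta])\ge\delta-\eta>\eta$. Given $y\in\mathcal O_{E_m(\theta)}$, write $\varpi^\eta y=\sum b_i\theta^i$, and lift each $b_i$ to $b_i'\in\mathcal O_{M_m}$. Then $\pi^{-\eta}\sum b_i'\theta'^i$ has the same residue as $[y]$. Thus $M_m(\theta')/M_m$ has degree and residue degree $q$, for all $m\ge n$.

Since $M_\infty$ is henselian with completion $L$, it follows that $L(\theta')=L'$. The henselian field $M_\infty(\theta')$ is separably closed in its completion $L'$. So $M'\subset M_m(\theta')$ for some $m$. The degree of $M_m(\theta')/M_0$ equals its residue degree, and this property passes to subextensions. ∎

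We use three kinds of oriented valuations on $R$.

* **Interior points.** Let $\xi_{w,\rho,\alpha}$ be the valuations of Lemma 2 attached to $v_{w,\rho}$. Put $\xi^+_{w,\rho}=\xi_{w,\rho,\infty}$.
* **Classical points.** Put $\xi_w(x)=(n,v(a_n))\in\mathbb Z\times\mathbb R$ and $\operatorname{ord}x=n$, where $n$ is the least index in (7) with $a_n\ne0$. This is the composite of the valuations of $R_{(s)}$ and $L_w$. As $L_w$ is algebraically closed, extensions of $\xi_w$ correspond to extensions of the discrete valuation, with the same stabilizers and the same $\operatorname{ord}$. So $a_{\xi_w}$ is the Artin conductor at $R_{(s)}$.
* **The boundary.** The map $\Lambda\to W(k)$ induces $R\to W(k)[[t]]/(p-\bar h)$. The target is a discrete valuation ring with uniformizer $t$. Let $\xi_\partial$ be the induced valuation on $R$. In terms of (7) with $w=0$, it is the least $n$ with $v(a_n)=0$, or $\infty$ if there is none.

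Interior points are defectless by Lemmas 2 and 3. The others are defectless because separable extensions of discretely valued fields have no defect.

**Lemma 4.** *We have $\xi^+_{w,r}\to\xi^+_{w,\rho}$ as $r\uparrow\rho$, $\ \xi^+_{w,r}\to\xi_{w,\rho,0}$ as $r\downarrow\rho$, $\ \xi^+_{w,r}\to\xi_w$ as $r\to\infty$, and $\xi^+_{0,r}\to\xi_\partial$ as $r\downarrow0$.*

*Proof.* Suppose $x$ has finite value at the proposed limit. Then the minimum in (8) at $r$ is eventually attained at one fixed index $n$ only. In the four cases, $n$ is respectively the largest minimizing index at $\rho$, the smallest minimizing index at $\rho$, the least index with $a_n\ne0$, and the least index with $v(a_n)=0$. Thus eventually
$$\xi^+_{w,r}(x)=(v(a_n)+nr,\,-n),\qquad\operatorname{ord}x=n.$$
This gives the required orders and comparisons. Finally, if $\xi_\partial(x)=\infty$, then for each fixed $n$ we have $v_{0,r}(x)>nr$ for small $r$. ∎

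## 4. The maximum principle

Let $f_0,f_1,\dots,f_m\in R$ have finite value at $\xi_\partial$. Fix a $G$-torsor over $R[1/f_0]$, a module $V$ as in §2, and real numbers $c_i$. Put
$$\mathcal E(\xi)=a_\xi(V)-\sum_{i\ge1}c_i\operatorname{ord}_\xi f_i.$$

**Proposition 5.** *If $\mathcal E(\xi_w)\le0$ for all $w\in\mathfrak n$, then $\mathcal E(\xi_\partial)\le0$.*

*Proof.* Call $(w,r)$ *bad* if $\mathcal E(\xi^+_{w,r})>0$. By Lemma 1, $\mathcal E$ is eventually equal to its value at the limit in each case of Lemma 4.

If $(w,r)$ is bad, then Lemma 2 and (4) give $\alpha\in k$ with $\mathcal E(\xi_{w,r,\alpha})>0$. By recentring and Lemma 4,
$$(w+[\alpha\varpi^r],\,r')\ \text{ is bad for all }r'>r\text{ sufficiently close to }r.\tag{9}$$

Suppose $\mathcal E(\xi_\partial)>0$. Then $(0,\rho_0)$ is bad for some $\rho_0>0$. Put $\delta=\frac12\min(\rho_0,\gamma_0)$. Since $p=h$ in $R$, we have $v_{w,r}(p)\ge2\delta$ whenever $w\in\pi^{\rho_0}\Lambda$ and $r\ge\rho_0$.

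*Claim. If $(w,\rho)$ is bad, with $w\in\pi^{\rho_0}\Lambda$ and $\rho\ge\rho_0$, then $(w+[a],\rho+\delta)$ is bad for some $a\in C$ with $v(a)\ge\rho$.*

For $a,b\in C$ of value at least $\rho$, we have $[a+b]-[a]-[b]\in p\pi^\rho\Lambda$. This error has value at least $\rho+2\delta$, so it does not affect recentring at any $r\in[\rho,\rho+\delta]$. For such $a$ and $r$, the oriented valuation $\xi^+_{w+[a],r}$ therefore depends only on the ball
$$B(a,r)=\{b\in C:v(b-a)\ge r\}.$$
Call this ball bad if $(w+[a],r)$ is bad. The ball $B(0,\rho)$ is bad.

A chain of bad balls has a common point $a$, by spherical completeness. If $r$ is the supremum of their parameters, then $B(a,r)$ is contained in all of them. It is bad, by the first limit in Lemma 4. Zorn's lemma now gives a minimal bad ball $B(a,r)$. If $r<\rho+\delta$, then (9) gives a smaller bad ball $B(a+\alpha\varpi^r,r')$. So $r=\rho+\delta$, proving the claim.

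Iterating the claim gives bad pairs $(w_n,\rho_n)$ with
$$w_0=0,\qquad\rho_n=\rho_0+n\delta,\qquad w_{n+1}=w_n+[a_n],\qquad v(a_n)\ge\rho_n.$$
The sum $w=\sum[a_n]$ converges in $\Lambda$ to an element of $\mathfrak n$, and $w-w_n-[a_n]\in\pi^{\rho_{n+1}}\Lambda$. By recentring, $(w,\rho_n)$ is bad for every $n$. Letting $n\to\infty$ gives $\mathcal E(\xi_w)>0$, a contradiction. ∎

## 5. Proofs of Theorems A and B

*Proof of Theorem A.* We first reduce to finite coefficients. Let $\mathcal L$ be a lisse lattice in a $\mathbb Q_\ell$-sheaf $\mathcal F$. On any given trait, $\operatorname{Sw}(\mathcal L/\ell^m)=m\operatorname{Sw}\mathcal F$, and $\dim(\mathcal L/\ell^m)^I-m\dim\mathcal F^I$ is nonnegative and bounded in $m$. So $\mathcal L/\ell^m$ satisfies the hypothesis with constants $mc_i$. The conclusion for $\mathcal F$ follows on dividing by $m$ and letting $m\to\infty$.

We may thus assume that $\mathcal F$ is given by a $G$-torsor and a finite module $V$. We may also assume that $\mathcal O$ is complete, with algebraically closed residue field $k$. Let $A_0$ be the local ring of $S$ at the image of the closed point. Let $f_i\in A_0$ be equations for the $D_i$. Choose $f_0\in A_0$, nonzero in $\mathcal O$, such that $\operatorname{Spec}A_0[1/f_0]$ maps into $U$.

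By Cohen factorization [AFH, Theorem 1.1], the map $A_0\to\mathcal O$ factors as $A_0\to A\twoheadrightarrow\mathcal O$, where $A$ is complete local and flat over $A_0$ with regular closed fibre. Hence $A$ is regular. Choose regular parameters $t,x_1,\dots,x_n$ with $\mathcal O=A/(x_1,\dots,x_n)$. By Cohen's structure theorem,
$$A=W(k)[[t,x_1,\dots,x_n]]/(p-h_0)\quad\text{for some }h_0\in(t,x_1,\dots,x_n).$$

Choose positive reals $\gamma_1,\dots,\gamma_n$ that are **linearly independent over $\mathbb Q$**. Put $h=h_0(t,\pi^{\gamma_1},\dots,\pi^{\gamma_n})$, and form $R$ as in §3. The substitution $x_i\mapsto\pi^{\gamma_i}$ defines a map $A\to R$. Its composite with the boundary map is the given surjection $A\to\mathcal O$. Pull the torsor back to $R[1/f_0]$. The desired inequality (1) is then $\mathcal E(\xi_\partial)\le0$.

Let $w\in\mathfrak n$, and let $\mathfrak q$ be the kernel of the local homomorphism $A\to\mathcal O_{L_w}$. The induced valuation dominates $A/\mathfrak q$ and takes the values $\gamma_1,\dots,\gamma_n$. By Abhyankar's inequality, its rational rank is at most $\dim A/\mathfrak q$. Hence $\dim A/\mathfrak q\ge n$, and $\operatorname{ht}\mathfrak q\le1$.

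By flatness, the closed point of the trait $\operatorname{Spec}R_{(t-w)}\to S$ therefore maps to a point of codimension at most one. Its generic point maps into $U$, since $f_0\neq0$ in $R$. If the closed point also maps into $U$, the conductor vanishes. Otherwise it maps to the generic point of some $D_i$, and the hypothesis applies. In both cases $\mathcal E(\xi_w)\le0$. Proposition 5 finishes the proof. ∎

*Proof of Theorem B.* Let $S$ be the affine space over $\mathbb Z[1/\ell]$ of tuples of forms of the given degrees. The complement of the locus $U$ of smooth complete intersections is the prime divisor $D$ defined by $\operatorname{Disc}$ [Be]. Its generic point has characteristic zero, and the fibre there has a single ordinary double point [SGA7, XVII].

The vanishing cycles at an ordinary double point have rank one [SGA7, XV]. Hence the inertia invariants in $H^q$ have codimension at most one. Apply Theorem A to the $q$-th cohomology sheaf of the universal family over $U$, with $c=1$, as allowed by (2). ∎

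## 6. Proof of Theorem C

We may assume that $\mathcal O$ is complete with algebraically closed residue field $k$. In this section $\pi$ is a uniformizer. Let $X$ be the curve, $\mathcal X$ its minimal regular model, and $\mathcal W$ the model defined by the equation. In case 1 we may assume that $F$ is primitive.

### The Deligne discriminant

For a proper flat Gorenstein model $\mathcal Y$, put $\lambda_i(\mathcal Y)=\det R\Gamma(\mathcal Y,\omega^{i})$. For smooth curves over any base there is an isomorphism $\mu:\lambda_2\to\lambda_1^{13}$, canonical up to sign and compatible with base change (Mumford, Deligne). Using it on $X$, define $\mathfrak d(\mathcal Y)$ by
$$\mu(\lambda_2(\mathcal Y))=\pi^{\mathfrak d(\mathcal Y)}\lambda_1(\mathcal Y)^{13}.$$
We use two known facts about regular models $\mathcal Y$.

* If the special fibre has $N(\mathcal Y)$ components, then $\mathfrak d(\mathcal Y)=f+N(\mathcal Y)-1$ ([Sa1, Theorem 1]; [Li1, Proposition 1]).
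* If $\mathcal Y$ has finitely many non-smooth points, this number is the sum of their Milnor numbers. For a local equation $F(x,y)=0$, the Milnor number is the length of $\mathcal O_{\mathcal Y}/(F_x,F_y)$ [Bl, Or].

**Lemma 6.** *In all three cases, $\mathfrak d(\mathcal W)=\nu(\Delta)$.*

*Proof.* Consider the affine space of coefficients over $\mathbb Z$, omitting $F=0$ in case 1. The line bundles $\lambda_i$ on it are trivial. So $\mu$ is a rational function, well defined up to sign and invertible where the curve is smooth. We show that $\mu=\pm\Delta$.

In case 1, $\mu=\pm\operatorname{Disc}^b$. A transversal nodal degeneration over $\mathbb C[[t]]$ gives $b=1$.

For $y^n=P$ with $n\ge2$, we have $\mu=u\operatorname{disc}(P)^b$ with $u\in\mathbb Z[1/n]^\times$. A degeneration with local equation $y^n=x^2-t$ gives $b=n-1$.

To find $u$, let $p\mid n$ and work over $W=W(\bar{\mathbb F}_p)$. Choose a monic $P(x)$ of degree $m$ whose discriminant and $x^{m-1}$-coefficient are units. The model is smooth above infinity. Its non-smooth points are the finitely many points of the special fibre where $P'=0$. Adding a general constant multiple of $p$ to $P$ makes the model regular there. Since $y$ is a unit at these points, their total Milnor number is
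$$\operatorname{length}\ (W/n)[x,y]/(P',\,y^n-P)=n(m-2)\,\nu_p(n).$$
Here we used that $P'$ modulo $n$ has degree $m-2$ and unit leading coefficient. Thus $u=\pm n^{n(m-2)}$.

In case 2, $\mu=\pm2^a\operatorname{disc}(Q^2+4P)^b$. At $Q=0$ it equals $\pm2^{4g}\operatorname{disc}P$, by the case $n=2$. Since $\operatorname{disc}(4P)=2^{8g+4}\operatorname{disc}P$, we get $b=1$ and $a=-4g-4$. ∎

For a regular model $\mathcal Y$, write $\lambda_i(\mathcal Y)=\pi^{b_i}\lambda_i(\mathcal W)$. Then
$$\nu(\Delta)-\big(f+N(\mathcal Y)-1\big)=13b_1-b_2.\tag{10}$$
Since $N\le N(\mathcal Y)$, it suffices to find one $\mathcal Y$ with $b_2\le13b_1$.

**Lemma 7.** *Let $\mathcal Y$ be a regular model with canonical divisor $\mathcal K$. If $Z$ is an effective vertical divisor whose components $E$ all satisfy $\mathcal K\cdot E\ge0$, then $H^1(Z,\omega^2|_Z)=0$.*

*Proof.* Suppose $Z\ne0$. We have $\mathcal K\cdot Z\ge0$ and $Z^2\le0$. If $Z^2=0$, then $Z$ is a rational multiple of the fibre, and $\mathcal K\cdot Z>0$ because $g\ge2$. So some component $E$ has $(\mathcal K-Z)\cdot E>0$. The kernel of $\omega^2|_Z\to\omega^2|_{Z-E}$ is a line bundle on $E$ of degree
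$$2p_a(E)-2+(\mathcal K-Z)\cdot E>2p_a(E)-2.$$
Its $H^1$ vanishes, and we conclude by induction on $Z$. ∎

### Hyperelliptic curves

The normalization of $\mathcal W$ is a finite flat double cover of $\mathbb P^1_{\mathcal O}$. It is again given by a Weierstrass equation, with no larger $\nu(\Delta)$ (cf. [Li2]). So assume that $\mathcal W$ is normal, and let $\psi:\mathcal Y\to\mathcal W$ be its minimal desingularization.

Write $\psi_*\omega_{\mathcal Y}=J\omega_{\mathcal W}$, where $J$ is an ideal of finite colength. Then $\psi_*\omega_{\mathcal Y}^2\supset J^2\omega_{\mathcal W}^2$. Also $R^1\psi_*\omega_{\mathcal Y}^2=0$, by Lemma 7 and the theorem on formal functions. Hence
$$b_1\ge\operatorname{length}\mathcal O_{\mathcal W}/J,\qquad b_2\le\operatorname{length}\mathcal O_{\mathcal W}/J^2.$$

At each closed point, the associated graded ring of $\mathcal O_{\mathcal W}$ is a quotient of $k[X_1,X_2,X_3]$. Taking initial forms, inverse images and initial monomials turns $J$ into a monomial ideal $J_0\subset k[X_1,X_2,X_3]$ of the same colength. The ideal obtained in this way from $J^2$ contains the squares of the monomials of $J_0$. These squares generate an ideal of colength $2^3\operatorname{colength}J_0$. So $b_2\le8b_1$. As $b_1\ge0$, (10) proves case 2.

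### Plane and superelliptic curves

Take $\mathcal Y=\mathcal X$, and put $H=H^0(\mathcal X,\omega)$. This lattice is the same for all regular models. The trace map from a regular model dominating $\mathcal W$ therefore gives $H\subset H^0(\mathcal W,\omega)$.

The equations give $H^1(\mathcal W,\omega)=\mathcal O$ and $H^1(\mathcal W,\omega^2)=0$. By duality, $H^1(\mathcal X,\omega)$ modulo torsion is $\mathcal O$, and the torsion contributes nonnegatively to $b_1$. By Lemma 7, $H^1(\mathcal X,\omega^2)=0$. Since $H\cdot H\subset H^0(\mathcal X,\omega^2)$, we obtain
$$b_1\ge\operatorname{length}H^0(\mathcal W,\omega)/H,\qquad b_2\le\operatorname{length}H^0(\mathcal W,\omega^2)/H\cdot H.\tag{11}$$

In both cases, adjunction gives a monomial basis of $H^0(\mathcal W,\omega)$, indexed by a set of exponents $\Sigma$ described below. The monomials indexed by $\Sigma+\Sigma$ span $H^0(\mathcal W,\omega^2)$.

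Suppose we can choose a decomposition $\gamma=\alpha+\beta$, with $\alpha,\beta\in\Sigma$, for each $\gamma\in\Sigma+\Sigma$, using each element of $\Sigma$ at most $c$ times in total. We claim that $b_2\le cb_1$.

Indeed, fix a monomial order and take a triangular basis of $H$,
$$h_\alpha=\pi^{e_\alpha}x^\alpha+\text{lower monomials}.$$
By (11), $\sum e_\alpha\le b_1$. The chosen products $h_\alpha h_\beta$ are triangular in the free module on $\Sigma+\Sigma$. Their span has colength $\sum(e_\alpha+e_\beta)\le cb_1$. Passing to the quotient $H^0(\mathcal W,\omega^2)$ proves the claim.

*Plane curves of degree $d$.* Here $\Sigma=\{\alpha\in\mathbb N^3:|\alpha|=d-3\}$. An element $\gamma\in\Sigma+\Sigma$ has either no odd coordinates or exactly two. So it equals $2\alpha$, or $\alpha+\beta$ with $\alpha-\beta$ a permutation of $(1,-1,0)$. Each $\alpha$ is used at most $2+6=8$ times. This proves case 1, and also case 3 when $m=n$.

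*The curves $y^n=P$ with $m=nr$ and $r\ge2$.* Here $\Sigma$ consists of the rows
$$\{(i,j):0\le i<N_j\},\qquad N_j=(n-1-j)r-1,\qquad0\le j\le n-2,$$
where $(i,j)$ stands for $x^iy^j$. The module $H^0(\mathcal W,\omega^2)$ has basis $x^iy^j$ with $0\le j\le n-1$ and $0\le i\le(2n-2-j)r-4$. These exponents lie in $\Sigma+\Sigma$ because $n\ge3$.

We obtain row $2j$ of $\Sigma+\Sigma$ from equal or adjacent entries of row $j$. This uses each entry at most four times.

For row $2j+1$, note that $N_{j+1}\le N_j\le3N_{j+1}$. Split row $j$ into $N_{j+1}$ consecutive nonempty blocks of size at most three. Pair the $i$-th entry of row $j+1$ with every entry of the $i$-th block, and with the last entry of the preceding block if there is one. This produces each sum exactly once. It uses each entry of the longer row at most twice, and each entry of the shorter row at most four times.

Thus $c=4+2+4=10$ works, and (10) proves case 3. ∎
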